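# Steiner point removal with nearly optimal distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weighted graph with $k$ terminals has a minor on the terminals alone that preserves all terminal distances within a factor $\sqrt{\log k}\,(\log\log k)^{O(1)}$. This improves Filtser's $O(\log k)$ bound and matches the known $\Omega(\sqrt{\log k})$ lower bound up to a power of $\log\log k$.

## 1. Introduction

Let $G$ be a connected graph with positive edge weights $w$, shortest-path metric $d$, and a set $T$ of $k$ terminals. A *terminal partition* splits the vertices into connected *clusters*, each containing one terminal, the *owner* of its vertices. Contracting the clusters gives a minor $M$ on $T$, in which an edge $tt'$ has weight $d(t,t')$. The *distortion* of $M$ is $\max d_M(t,t')/d(t,t')$. The Steiner point removal problem asks for the least distortion that a minor on $T$ can always achieve.

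**Previous results.** The answer for trees is $8$ [G, CXKR], and it is a constant for graphs excluding a fixed minor [CCLMST]. For general graphs the following was known.

- Kamma, Krauthgamer and Nguyen [KKN] proved an upper bound of $O(\log^5k)$. Cheung [Ch] improved it to $O(\log^2k)$, and Filtser [F] to $O(\log k)$. For the expected distortion of a random minor, the best bound was also $O(\log k)$ [EGKRTT].
- Chen and Tan [CT] proved a lower bound of $\Omega(\sqrt{\log k/\log\log k})$. Chandrasekaran, Chekuri, Chen and Zhu [CCCZ] recently improved it to $\Omega(\sqrt{\log k})$.

We show that the lower bound has the correct exponent.

**Theorem 1.** *There is an absolute constant $c$ such that every connected weighted graph with $k\ge16$ terminals has a minor on its terminals with distortion $O\big(\sqrt{\log k}\,(\log\log k)^c\big)$.*

Thus the worst-case distortion of Steiner point removal is $(\log k)^{1/2+o(1)}$. The theorem is existential, and we do not optimize $c$.

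**Outline.** Let $s\approx\sqrt{\log k}$ and $K=2^s$. We build a partition in $s$ stages and then modify it.

Where only $K^{O(1)}$ clusters are nearby, it is enough to protect one short walk for each pair of them. Random radii leave each such walk with about $\log K=s$ hops (Section 6).

Where more clusters are nearby, we grow one cluster until it touches many others (Section 5). Such clusters are later joined by a sparse random network of routes with $O(s)$ hops (Section 3). The network is so thin that it adds only $O(s)$ hops to any route we need (Section 4). Places where it would be congested are identified in advance and clustered at an earlier stage.

The sparse/dense dichotomy is familiar from distance oracles and hopsets [TZ, BP]. Counting hops in the cluster graph follows [CCLMST]. We also use exponential shifts [MPX, MPVX], the slices and detours of [Ch, F], least-element lists [Co], and Beck's idea of treating dangerous events separately [B].

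## 2. Preliminaries

We may assume that $k$ is larger than any required constant. Put
$$L=\lceil\log_2k\rceil,\quad s=\lceil\sqrt L\rceil,\quad K=2^s,\quad N=K^{25},\quad q=\lfloor\log_2s\rfloor+1,\quad \varepsilon=q^{-3}.$$
Then $K^s\ge k$, and $K$ exceeds every fixed power of $L$. The notation $O^*(\cdot)$ hides a factor $q^{O(1)}$.

**Fact 2** [MPX, MPVX]. *Let $\xi_i$ be independent exponential variables of rate $\beta$, and let $a_i\in\mathbb R\cup\{-\infty\}$, not all $-\infty$. The probability that more than $j$ of the numbers $a_i+\xi_i$ are within $y$ of their maximum is at most $(1-e^{-\beta y})^j$.*

This follows from memorylessness, after conditioning on the $(j+1)$st largest value and on which indices exceed it.

**Fact 3** (local lemma; see [HSS, Theorem 2.1]). *Consider bad events determined by independent variables. Suppose that numbers $x_A\in(0,1)$ satisfy $\Pr[A]\le x_A\prod(1-x_B)$, where $B$ ranges over the other bad events sharing a variable with $A$. Then all bad events are avoided with positive probability. Conditioning on this multiplies the expectation of a nonnegative function by at most $\prod(1-x_B)^{-1}$, where $B$ ranges over the bad events sharing a variable with that function.*

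The last assertion is stated in [HSS] for events. It extends to functions by integrating over level sets.

### 2.1 Normalization

By [KNZ], $G$ has a weighted minor with $O(k^4)$ vertices that contains $T$ and preserves terminal distances exactly. Pass to this minor.

Sort its weights $w_1\le w_2\le\cdots$, and define $w'_1=k$ and $w'_{i+1}/w'_i=\min(w_{i+1}/w_i,k^6)$. The ratios $f_i=w_i/w_i'$ are nondecreasing, and change only where $w'$ jumps by $k^6$. Let edge $i$ be the heaviest on a $w'$-shortest $t$–$t'$ path, so that $w_i'\le d'(t,t')\le O(k^4)w_i'$. Edges with ratio below $f_i$ contribute at most $w_i'/2$ to any simple path, so $d(t,t')\ge f_id'(t,t')/2$. A path of $w'$-weight at most $k\,d'(t,t')$ uses no edge with ratio above $f_i$. Hence distortion $\alpha\le k$ for $w'$ gives distortion at most $2\alpha$ for $w$. We may therefore assume that all weights lie in $[k,2^{k^{O(1)}}]$.

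Define
$$D(v)=1+d(v,T),\qquad |uv|=\frac{q\,w(uv)}{\min(D(u),D(v))}.$$
We call $|uv|$ the *length* of the edge, as opposed to its *weight*. Subdivide each edge geometrically from both ends so that all lengths are at most $1/3$. The resulting graph has $n=k^{O(1)}$ vertices. A terminal partition of it restricts to one of the unsubdivided graph with the same minor.

The function $q\ln D$ is $1$-Lipschitz with respect to length. Distinct terminals have $d(t,t')\ge k$, and every walk between them contains a vertex with $D\ge k/3$.

### 2.2 Cells and heights

**Lemma 4.** *There are a spanning forest, with one tree rooted at each terminal, and a function $h$ such that:*

1. *$q\ln D-2\le h\le q\ln D$, and $h$ is $3$-Lipschitz with respect to length;*
2. *$h$ increases by at least $|e|/2$ along each forest edge $e$, from parent to child;*
3. *every walk of length at most $1$ meets $O(L^2)$ trees.*

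We call this the *base forest*, its trees *cells*, and $h$ the *height*.

*Proof.* Take a shortest-path forest from $T$. Give its edges cost $0$ when traversed away from $T$, and give every other traversal of an edge $e$ cost $|e|$. Let $c(t,v)$ be the resulting directed distance. Draw independent exponentials $\xi_t$ of rate $\beta=3\ln n$, and put $\Phi(v)=\max_t(\xi_t-c(t,v))$. By Fact 2 we can fix an outcome in which all $\xi_t\le1$, all maximizers are unique, and at each vertex $O(L)$ terminals are within $2/\beta$ of the maximum.

Assign each vertex to its maximizer. Each terminal is assigned to itself, since $c(t',t)\ge q\ln(k/3)>1$ for $t'\ne t$. Cheapest walks from $t$ to its vertices stay among its vertices, so they provide a rooted tree.

The function $\Phi$ is $1$-Lipschitz with values in $[0,1]$, so $h=q\ln D-2\Phi$ satisfies (1). Along a tree edge of cost $0$, $\Phi$ is constant and $q\ln D$ increases by at least $|e|/2$. Along any other tree edge, $\Phi$ decreases by $|e|$. This gives (2). Finally, every ball of length-radius $1/\beta$ meets $O(L)$ trees, and $O(L)$ such balls cover the walk in (3). ∎

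A *climb* is a concatenation of walks of length at most $100$ whose starting heights have strictly increasing integer parts. A *cone walk* starts at a terminal and is a concatenation of at most $10^5q$ climbs. A *scale* is a power of two between $1$ and $\max D$. There are $k^{O(1)}$ scales.

**Lemma 5.** *There is $C=O(q)$ with the following properties. If $u$ precedes $v$ on a cone walk from $t$, then $D(u)\le CD(v)$, and the part from $t$ to $v$ has weight at most $CD(v)$. For every $\sigma$, the vertices of the walk with $\sigma\le D<2\sigma$ meet $O(q^2L^2)$ cells.*

*Proof.* Within a climb, the height never falls more than $O(1)$ below an earlier height. Thus $h(u)\le h(v)+O(q)$, and $D(u)=O(D(v))$. A piece starting at height about $i$ has weight $O(e^{i/q}/q)$. Summing a geometric series, each climb contributes weight $O(D(v))$ before $v$. Each climb has $O(q)$ pieces meeting the range $\sigma\le D<2\sigma$, and each piece meets $O(L^2)$ cells. ∎

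### 2.3 Leaders

The following device removes any dependence on the number of scales. Give the terminals distinct priorities so that, for each terminal $t$, the highest-priority terminal within distance $y$ of $t$ changes $O(L)$ times as $y$ grows. A random order has this property [Co].

The *leader* $\lambda(v)$ of a vertex $v$ is the highest-priority terminal within distance $L^2D(v)$ of $v$. Call $v$ *heavy for $t$* if
$$d(t,\lambda(v))\le D(v)/L^2.$$
Call a scale $\sigma$ *busy for $t$* if the balls around $t$ of radii $\sigma/L^2$ and $4L^2\sigma$ have different highest-priority terminals. Each terminal has $O(Lq)$ busy scales. Moreover,
$$\sigma\le D(v)<2\sigma,\quad d(t,v)\le LD(v),\quad \sigma\text{ not busy for }t\quad\Longrightarrow\quad v\text{ is heavy for }t,\tag{1}$$
because the ball defining $\lambda(v)$ then lies between those two balls.

## 3. A thin network

A *$\sigma$-connector* has two terminal *ends* $t,t'$ with $d(t,t')>\varepsilon\sigma$. It consists of two cone walks, its *halves*, from $t$ and $t'$ to a common vertex $x$ with $\sigma\le D(x)<2\sigma$. Its weight is at most $4C\sigma$, so $\sigma\ge k/(4C)$. Two $\sigma$-connectors are *parallel* if their ends can be matched so that matched ends are within distance $\varepsilon\sigma$.

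A vertex $v$ on the half from $t$ is *marked* if $v=t$, or $D(v)>\varepsilon\sigma/(4C^2)$, or $v$ is not heavy for $t$. The connector *marks* the cells containing its marked vertices. By (1) and Lemma 5, it marks at most $L^4$ cells.

### 3.1 An experiment

Given $A\subseteq T$ and a list of $\sigma$-connectors with ends in $A$, do the following.

1. Put each terminal of $A$ in a set $S$, independently with probability $1/N$.
2. Scan the list. *Keep* a connector if both ends are in $S$, it is not parallel to a previously kept connector, and it has a common end with every previously kept connector with which it shares a marked cell. The kept connectors form a simple unweighted graph $H$ on $S$.
3. Draw independent exponentials $r(u)$ of rate $\ln K$, and put $\operatorname{val}(v)=\max_{u\in S}(r(u)-d_H(u,v))$. Group the vertices by their maximizer $u$, and span each group by a shortest-path tree from $u$.

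The result is a rooted forest in $H$ of depth at most $\max r$. It *serves* $(t,t')$ if some tree contains vertices $u,u'$ with $d(t,u),d(t',u')\le\varepsilon\sigma$.

For fixed $H$ and $t,t'\in S$,
$$\Pr\big[t,t'\text{ are in the same tree, or }|\operatorname{val}(t)-\operatorname{val}(t')|>2\big]\ge K^{-2}.\tag{2}$$
Indeed, by Fact 2, with probability at least $K^{-2}$ one $u$ maximizes $r(u)-\min(d_H(u,t),d_H(u,t'))$ with a lead of more than $2$. Then either both terminals choose $u$, or their values differ by more than $2$. If $tt'$ is an edge of $H$, only the first alternative is possible.

### 3.2 The hierarchy

**Lemma 6.** *There are sets $A_s=T,A_{s-1},\dots,A_0=\varnothing$ of terminals, and lists $E_{j,\sigma}$ of $\sigma$-connectors with ends in $A_j$, such that for each $j\ge1$:*

1. *each cell is marked by at most $NK^6$ entries of the lists $E_{j,\sigma}$, in total over all $\sigma$;*
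2. *if a $\sigma$-connector has ends $t,t'\in A_j$ and avoids the cells of $A_{j-1}$, then the experiment for $E_{j,\sigma}$ serves $(t,t')$ with probability at least $1/(4K^2)$, conditioned on $t,t'\in S$.*

*Proof.* Given $A_j$, start with empty lists. Call a cell *full* once $NK^6$ entries mark it. While some connector with ends in $A_j$ avoids all full cells and violates the probability bound, append it to the list for its scale. At the end, let $A_{j-1}$ consist of the roots of the full cells. Both properties then hold. It remains to bound the number of steps, for which we use
$$\Psi=\sum_\sigma\mathbb E\sum_{v\in S}\big(\operatorname{val}(v)-r(v)\big).$$

*Each step increases $\Psi$.* Appending a connector $e$ with ends $t,t'$ cannot lower any value. Condition on $t,t'\in S$. With probability at least $1-L^4NK^6/N^2\ge1/2$, no entry with both ends in $S\setminus\{t,t'\}$ shares a marked cell with $e$. Fix such an $S$.

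If $e$ is parallel to a kept connector, then (2), applied to that connector, shows that $(t,t')$ is already served with probability at least $K^{-2}$. Otherwise $e$ is kept. Then (2) shows that, with probability at least $K^{-2}$, either the pair is already served or adding $e$ raises some value by at least $1$. By the choice of $e$, the potential $\Psi$ increases by at least $1/(4K^2N^2)$.

*The potential is bounded.* By (1), $\sigma$ is busy for at least one end of every $\sigma$-connector. Also by (1), each vertex of $H$ has at most one neighbor for which $\sigma$ is not busy, since two such edges would be parallel. Summed over all scales, the expected number of non-isolated vertices is therefore $O(Lq|A_j|/N)$. Isolated vertices contribute nothing to $\Psi$, and $\mathbb E\max r=O(s)$. Thus $\Psi=O(sLq|A_j|/N)$.

So there are at most $K^3N|A_j|$ steps, and
$$|A_{j-1}|\le\frac{L^4K^3N|A_j|}{NK^6}\le\frac{|A_j|}{K^2}.$$
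Since $K^s\ge k$, we get $A_0=\varnothing$. ∎

Fix this hierarchy. The *level* of a terminal is the least $j$ for which it belongs to $A_j$.

### 3.3 Sampling the network

A *request* is a tuple $(j,x,Y,Y')$, where $Y,Y'\subseteq A_j$ each have size $N$, and every member of $Y\cup Y'$ has a cone walk to the vertex $x$ avoiding the cells of $A_{j-1}$.

**Proposition 7.** *Given $k^{O(1)}$ requests and $k^{O(1)}$ sets of at most $K$ cells, there is a rooted forest $F$ on $T$, whose edges are connectors, such that:*

- *(a) Edges without a common end mark no common cell. Edges with a common end have the same scale and are not parallel.*
- *(b) For each request there are $t\in Y$, $t'\in Y'$ and terminals $u,u'$ with $d(t,u),d(t',u')\le\varepsilon D(x)$, such that $u$ and $u'$ are joined by at most $6s$ edges of $F$ of scale at most $D(x)$.*
- *(c) For each given set of cells, the edges of $F$ that mark one of them have a vertex cover of size $O(s)$.*

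*Proof.* Run the experiment $K^6$ times for each list $E_{j,\sigma}$, independently, and order all the runs. Put an edge of a run's forest into $F$ unless it shares a marked cell with a kept connector of an earlier run. Since the cells of the ends are marked, edges of $F$ from different runs have no common end. So $F$ is a forest satisfying (a).

Call a list entry in a particular run *present* if both its ends are sampled. A *matching* is a set of entries in which those from the same run have disjoint ends. The presence events in a matching are independent. For any cell, the expected number of present entries marking it is at most $K^{-19}$ in one run, and at most $sK^{-13}$ over all runs.

For (c), the probability that some present matching has $m$ entries, each marking one of $K$ given cells, is at most $(sK^{-12})^m\le K^{-m}$. Take $m=O(s)$ large enough for a union bound, and use the ends of a maximal matching as the cover.

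For (b), fix a request and the scale with $\sigma\le D(x)<2\sigma$. If some $t\in Y$ and $t'\in Y'$ are within distance $\varepsilon\sigma$, take $u=u'=t$. Otherwise Lemma 6(2) applies to every pair in $Y\times Y'$. In one run for $E_{j,\sigma}$, let $X$ count the pairs that are sampled and served. Then $\mathbb EX\ge1/(4K^2)$ and
$$\mathbb EX^2\le\mathbb E|S\cap Y|^2\cdot\mathbb E|S\cap Y'|^2\le4.$$
Hence $\Pr[X>0]\ge1/(64K^4)$. Also $\Pr[\max r>3s]\le k^{-2}$. So with probability at least $K^{-5}$, the run's forest contains a route as in (b). Choose one by a fixed rule.

We must show that earlier runs rarely destroy it. For a cell, let $y$ be the probability that the route exists and marks that cell. Each value of $y$ is at most $K^{-19}$, and their sum is at most $6sL^4$. For an entry $e$, let $y(e)$ be the sum of $y$ over the cells it marks. Then $y(e)\le b:=K^{-18}$, and summing over the entries of all runs gives
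$$\mu:=\sum_eN^{-2}y(e)\le6sL^4\cdot sK^{-13}\le K^{-12}/4.$$
By independence,
$$\mathbb E\sum_{J\text{ a present matching}}\ \prod_{e\in J}\big(\exp(y(e)/b)-1\big)\le\exp(2\mu/b).$$
If one present matching has total $y$-value $a$, its subsets contribute $\exp(a/b)$ to the sum. So, except with probability $e^{-K}$, every present matching has total value at most $2\mu+Kb\le K^{-12}$.

By Lemma 6(1) and Chernoff's bound, all the graphs $H$ have maximum degree at most $2K^6$, except with probability $e^{-K}$. The kept connectors then split into $4K^6$ matchings. Thus the cells they mark have total value at most $4K^{-6}\le K^{-5}/2$.

Whenever the earlier runs satisfy this last bound, the next run for $E_{j,\sigma}$ supplies a route lying in $F$ with conditional probability at least $K^{-5}/2$. The request therefore fails with probability at most $2e^{-K}+e^{-K/2}$. A union bound finishes the proof. ∎

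## 4. Inserting the network into a partition

Suppose we have a terminal partition in which every vertex is reached from its owner by a cone walk inside its cluster. A *$\sigma$-chain* is a sequence of terminals $t_0,\dots,t_m$ with $m\le L$, where consecutive clusters are equal or are joined by a specified edge. The endpoints of these edges must have $D\le\sigma$ and must lie within distance $\sigma$ of one vertex.

**Proposition 8.** *Given such a partition, and $k^{O(1)}$ requests and chains, there are a forest $F$ satisfying Proposition 7(b) and a new terminal partition whose minor $M$ has the following property. If $d_M\le L^{2/3}d$ for all terminal pairs at distance less than $\ell$, then:*

- *(i) the ends of each edge of $F$ of scale $\sigma\le L^{0.2}\ell$ are at $d_M$-distance $O^*(\sigma)$;*
- *(ii) each given $\sigma$-chain with $\sigma\le L^{0.1}\ell$ satisfies $d_M(t_0,t_m)=O^*((m+s)\sigma)$.*

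*Proof.* Turn each chain into a walk $W$: for each step, follow a cone walk from $t_i$ to the specified edge, cross it, and follow a cone walk backwards to $t_{i+1}$. Put $\sigma'=(C+1)\sigma$. All vertices of $W$ have $D\le\sigma'$ and lie within distance $\sigma'$ of one vertex. By Lemma 5, those with $D\ge\sigma'/L$ meet at most $K$ cells. Apply Proposition 7 to these sets of cells and the given requests.

**Step 1: dividing the connectors among their ends.** Let $c$ be the child end of an edge of $F$ of scale $\sigma$. The *leg* of $c$ is the part of its half before the first vertex with $D>\varepsilon\sigma/(4C)$. Define sets $Z_t$ from the leaves of $F$ upwards. The set $Z_t$ consists of $t$, its leg if it has a parent, and one *prefix* for each child $c$: the part of the connector from $t$ that precedes its first vertex in $Z_c$.

A prefix vertex on the child's half has $D>\varepsilon\sigma/(4C^2)$, by Lemma 5. Consequently, for some $C'=O^*(1)$, a shortest-path tree of $G[Z_t]$ rooted at $t$ satisfies
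$$d(t,v)\le C'D(v),\qquad D(u)\le C'D(v)\quad\text{whenever $u$ is an ancestor of $v$}.\tag{3}$$
Also, every unmarked vertex that a connector contributes to $Z_t$ lies on $t$'s own half, and so is heavy for $t$.

We claim that **a vertex in $Z_t\cap Z_{t'}$, with $t\ne t'$, is heavy for $t$ or for $t'$**. If it comes from two edges without a common end, it is unmarked in one of them by Proposition 7(a), and the claim follows.

No other overlap is possible. If the leg of $c$ in an edge $pc$ met another edge $pu$, then $c$ would be within $\varepsilon\sigma/2$ of $p$ or $u$. The first case contradicts the definition of a connector, and the second makes the edges parallel. In the remaining cases, the two parts belong to the same set, or one is a prefix that was stopped before the set containing the other.

**Step 2: resolving overlaps.** Call the vertices of $\bigcup Z_t$ *network vertices*. Each network vertex $v$ selects, among the $t$ with $v\in Z_t$, the one closest to $\lambda(v)$, with ties broken by a fixed order. It points to its parent in that tree. By (3), a terminal lies only in its own set.

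Follow the pointers from $v\in Z_t$. Suppose that the tree being followed changes at $v_1,v_2,\dots$ to the trees of $t_1,t_2,\dots$, where possibly $v_1=v$. Put $\lambda_i=\lambda(v_i)$ and $\delta_i=d(t_i,\lambda_i)$. The claim gives $\delta_i\le D(v_i)/L^2$.

By (3), $\lambda_{i+1}$ is within $O^*(D(v_i))$ of $v_i$, so its priority is at most that of $\lambda_i$. If the two leaders are equal, then $(\delta_i,t_i)$ decreases lexicographically. So the pointers lead to a terminal, which we take as the new owner $g(v)$.

If the two leaders differ, then $L^2D(v_{i+1})<d(\lambda_i,v_{i+1})\le\delta_i+C'D(v_{i+1})$. Hence $D(v_{i+1})\le2\delta_i/L^2$, which gives $\delta_{i+1}\le\delta_i/4$ and $d(\lambda_i,\lambda_{i+1})\le3\delta_i/2$. Backward induction now shows that $d(g(v),\lambda_i)\le2\delta_i$ for every $i$. In particular,
$$d(v,g(v))=O^*(D(v)).\tag{4}$$

We also need a local statement. Fix $x$ and $\sigma$. There is a terminal $\lambda^*$ such that, for all $t$ and all $v\in Z_t$ with $D(v)\le\sigma$ and $d(v,x)\le\sigma$:

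> **(5)** $g(v)$ is within $O^*(\sigma/L)$ of $t$ or of $\lambda^*$. The second alternative holds if $v$ is heavy for $t$ and $D(v)\ge\sigma/L$.

To see this, consider the vertices $u$ that occur as $v_1$ for such a $v$, or as a heavy $v$. Both $u$ and $\lambda(u)$ are within $O^*(\sigma)$ of $x$. Those with $D(u)\ge\sigma/L$ all have the same leader $\lambda^*$, because each of their leaders lies in the defining ball of each of the others. If $D(v_1)<\sigma/L$, then $g(v)$ is within $O^*(\sigma/L)$ of $t$. If there is no change of tree, then $g(v)=t$. Finally, if $v$ is heavy for $t$ and $D(v)\ge\sigma/L$, then $t$ itself is within $\sigma/L^2$ of $\lambda^*$. This proves (5).

**Step 3: the other vertices.** Delete the network vertices from each old cluster. In each remaining component, take a vertex $v$ minimizing $D$. Follow its cone walk backwards to the first network vertex $u$, and give the whole component the owner $g(u)$.

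The result is a terminal partition. For every $v'$ in the component, $D(u)\le CD(v')$, and both $u$ and $v'$ are within $CD(v')$ of the old owner. So (4) holds for all vertices.

**Step 4: distances.** By the hypothesis on $\ell$, at the scales in (i) and (ii) a set of terminals of $d$-diameter $O^*(\sigma/L)$ has $d_M$-diameter at most $\sigma$. By (4), crossing an edge of $G$ with $D=O^*(\sigma)$ costs $O^*(\sigma)$ in $M$.

For (i), let $pc$ be the edge. Walk from $p$ along its prefix into $Z_c$, and then along the tree of $Z_c$ to $c$. By (5), the new owners on this walk fall into three classes of $d$-diameter $O^*(\sigma/L)$. Repeatedly jump to the last vertex of the current class and cross the next edge. The total cost is $O^*(\sigma)$.

For (ii), we may assume that the $t_i$ are not all equal, so that $\sigma'>L$. Call a vertex of $W$ *special* if it is a network vertex or has $D<\sigma'/L$. We show that the new owners of special vertices fall into $O(m+s)$ classes of $d_M$-diameter $O^*(\sigma)$.

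A vertex with $D<\sigma'/L$ has its new owner within $O^*(\sigma/L)$ of some $t_i$. For any other special vertex $v\in Z_t$, apply (5) with $\sigma'$. The owners near $\lambda^*$ form one class. In the remaining case, $g(v)$ is near $t$, and $v$ is marked in the edge that contributed it to $Z_t$. That edge has an end $p$ in the vertex cover of Proposition 7(c). Thus $t$ is $p$, the parent of $p$, or a child of $p$ whose leg contains $v$. Let $\sigma_p$ be the common scale of the edges at $p$.

- If $\sigma_p\le4C\sigma'/\varepsilon$, all these terminals are within $d_M$-distance $O^*(\sigma)$ of $p$, by (i).
- Otherwise at most one child occurs. Two such children would be within $4C\sigma'<\varepsilon\sigma_p$ of each other, so their edges would be parallel.

Each $p$ therefore accounts for at most three classes, as required.

Now traverse $W$. At a special vertex, jump to the last special vertex of its class. At any other vertex, advance to the end of the current run of nonspecial vertices in one old cluster; all of them have the same new owner. Then cross one edge and repeat. This takes $O(m+s)$ steps, each of cost $O^*(\sigma)$. ∎

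## 5. Growing the first partition

We assign vertices gradually. Initially only the terminals are assigned, each to itself. Write $U$ for the current set of unassigned vertices. The *$U$-distance* is the least length of a walk within $U$. A vertex $x\in U$ *sees* an assigned vertex $a$ *within $r$* if they are joined by a walk of length at most $r$ whose only assigned vertex is $a$.

Every assigned vertex has an owner and a *tag*. The tag is either *plain*, as for the terminals, or names a *star*. Stars, defined below, have levels in $\{1,\dots,s\}$. The *type* of a plain vertex is its owner. The type of any other assigned vertex is the level of its star.

### 5.1 The procedure

**Moves.** A move has a set of *sources*. A source is a directed edge from an assigned vertex, its *tail*, into $U$. In an *ordinary move*, every edge costs its length. In an *$i$-move*, all tails have height in $[i,i+1)$, and there is one exception to these costs: a base forest edge costs $0$ when traversed from a parent of height less than $i+1$ to its child.

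Let $c_z(v)$ be the least cost of a walk that starts with the source $z$ and continues in $U$ to $v$. Each source receives a radius $R_z\in[10,12]$, chosen in Section 6. A vertex $v\in U$ joins the source maximizing $R_z-c_z(v)$ if this maximum is nonnegative, with ties broken by a fixed order. It inherits the owner and tag of the tail.

A cheapest walk from the winning source to $v$ is won entirely by that source. So clusters remain connected, and such walks define *pointer paths* from each owner to its vertices.

The *range* of a move is the set of $v\in U$ with $c_z(v)\le12$ for some source $z$. A walk of cost at most $12$ from a source has length at most $100$. Indeed, its paid edges lower the height by at most $36$, and its free edges end below height $i+2$. By Lemma 4(2), the free edges have total length at most $76$.

**Relief.** Put $\rho=2000$. Call $x\in U$ *crowded* if it sees, within $\rho$, plain vertices with $N$ different owners of the same level. Initially no vertex is crowded. Whenever a move creates crowded vertices, we immediately do the following.

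Choose a maximal set of crowded vertices with pairwise $U$-distances greater than $10\rho$. Each chosen $x$ is the center of a new star. Record a level $j$ at which it is crowded, and a set $Y$ of $N$ *witnesses*: owners of level $j$ whose plain vertices it sees. Since $x$ was not crowded before the move, it sees within $\rho$ a newly assigned plain vertex with an owner of level $j$. The first edge of the walk from that vertex to $x$ is the star's source.

Perform $2\rho$ ordinary moves. The first uses these sources and tags the vertices it assigns with the corresponding stars. Each later move uses all edges into $U$ from vertices assigned during this relief.

Each of these moves advances by at least $9$ and at most $12$. After $\lceil2\rho/9\rceil$ moves, the ball of radius $\rho$ around each center is assigned, while each star is still within $4\rho$ of its own center. Here distances refer to $U$ at the start of the relief. Each star therefore takes its entire ball, so its cluster equals or touches the cluster of every witness. After $2\rho$ moves all crowded vertices are assigned. No plain vertices were added, so no vertex is now crowded.

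**Sweeps.** To *sweep from a set $Z$*, perform an $i$-move for each $i=-2,-1,0,\dots$ up to the largest height. Its sources are all edges into $U$ from vertices of height in $[i,i+1)$ that belong to $Z$ or were assigned by earlier moves of this sweep. Relief moves do not count as moves of the sweep.

**Stages.** Let $2^{\nu(j)}$ be the largest power of two dividing $j$. For $j=1,\dots,s$, stage $j$ has three steps.

1. Perform twelve ordinary moves. Each uses all edges into $U$ from vertices assigned so far in stages $j'$ with $j-2^{\nu(j)}<j'\le j$.
2. Sweep from the terminals of level $j$ and the plain vertices assigned so far in this stage.
3. Sweep from the star-tagged vertices assigned so far in this stage.

### 5.2 Properties

**Lemma 9.** *For any choice of the radii:*

- *(a) At the start of every move, each $x\in U$ sees at most $s(N+1)$ types within $1900$.*
- *(b) By the end of stage $j$, all cells of $A_j$ are assigned. In particular, the procedure ends with a terminal partition.*
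- *(c) For any interval of heights of length $O(1)$, only $O(1)$ moves per stage have a range meeting that interval.*
- *(d) For a fixed vertex $v$, at most $q+1$ stages $j'$ have the following property: $v$ is joined to a vertex assigned in stage $j'$ by a walk of length at most $101$, all of whose vertices are assigned in stage $j'$ or later.*
- *(e) Each pointer path is a concatenation of at most $5000q$ climbs, and hence is a cone walk.*
- *(f) Let $a$ be tagged by a star of level $j$. Each witness $t$ of the star has a walk to $a$ that consists of at most $20000q$ climbs and avoids the cells of $A_{j-1}$. The clusters of $t$ and $a$ are equal or are joined by an edge of this walk.*

*Proof.* (a) Outside a relief, no vertex is crowded. During a relief, any plain vertex seen within $1900$ has an owner whose plain vertex was seen within $2000$ before the triggering move: follow the pointer path back to its tail if necessary.

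(b) Suppose that $v$ is a tail of an $i$-move, or is assigned by it at height less than $i+1$. Then its unassigned children in the base forest are reached by free edges and are assigned in that move. A vertex assigned at a greater height is treated by a later move of the sweep. So, at the end of stage $j$, all children of assigned nonterminals and of terminals of level at most $j$ are assigned.

(c) Step 1 and its reliefs contain $O(1)$ moves. An $i$-move and its relief have their ranges within $O(1)$ of height $i$.

(d) Let $v$ be assigned in stage $j$, and put $j^*=j'+2^{\nu(j')}$. Since $\nu(j^*)>\nu(j')$, Step 1 of stage $j^*$, if that stage occurs, extends every assigned vertex of the walk. Twelve moves advance by at least $108$. Hence $j'\le j\le j^*$. Apart from $j'=j$, at most one $j'$ satisfies this for each value of $\nu(j')$.

(e) The part of a pointer path created in one stage uses at most twelve moves of Step 1, two sweeps, and one relief. There is at most one relief because stars start from plain vertices. Each sweep contributes one climb, and each other move contributes at most one. When the path passes from stage $j'$ to a later stage $j$, we have $j-2^{\nu(j)}<j'<j$, so $\nu(j')<\nu(j)$. Thus at most $q$ stages contribute.

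(f) Follow the pointer path from $t$ to the vertex seen by the center. Continue to the center, then to the tail of the star's source, and then along the pointer path to $a$. A terminal of level $j$ acquires vertices only from stage $j$ on. So the star was created in stage $j$ or later, and every vertex of this walk other than $t$ was assigned in such a stage. Now use (b) and $t\notin A_{j-1}$. The required edge is the one entering the ball around the center. ∎

### 5.3 Protected links

A *link* for a move is a walk of length at most $203$ such that, just before the move, its two ends are assigned and its interior lies in $U$ and meets the range. Its type is the ordered pair of the types of its ends.

Before each move, we *protect* a maximal family of links for that move in which links of the same type have interiors at $U$-distance greater than $3000$. So every link is within $U$-distance $3000$ of a protected link of the same type.

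**Proposition 10.** *The radii can be chosen so that, for every protected link, the owners of its ends are joined by a chain of $O(q^2s)$ steps whose specified edges lie on the link.*

## 6. Choosing the radii

This section proves Proposition 10. A protected link may be assigned over many moves, and later links depend on earlier choices. We therefore use the local lemma move by move, while tracking the damage to each link.

### 6.1 Counting near ties

**Lemma 11.** *Let $\xi_z$ be independent exponentials of rate $\beta$. For rows $r=1,\dots,m$, let $v_{rz}=a_{rz}+\xi_z$, where $a_{rz}\in\mathbb R\cup\{-\infty\}$. Fix $\eta>0$, and put $\operatorname{top}_r=\max(\eta,\max_zv_{rz})$. Define:*

- *$X$, the number of $z$ that attain $\operatorname{top}_r$ in no row, but have $v_{rz}\ge\operatorname{top}_r-2\eta$ in some row;*
- *$X'$, the number of $z$ with $v_{rz}\ge-\eta$ in some row with $\operatorname{top}_r=\eta$.*

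*If $p=e^{2\beta\eta}-1<1/7$, then $\mathbb Ee^{2X}$ and $\mathbb Ee^{2X'}$ are at most $(1-7p)^{-m-1}$.*

*Proof.* For every $\theta$,
$$\Pr[\theta-2\eta\le\xi_z\le\theta]\le p\Pr[\xi_z>\theta].\tag{6}$$
Fix a set $J$ of $i$ indices and condition on the other variables. For $z\in J$, let $\theta_z$ be the threshold for $\xi_z$ above which $v_{rz}$ exceeds $\eta$ and all entries outside $J$ in at least one row. If $X$ counts all of $J$, then $\xi_z\in[\theta_z-2\eta,\theta_z]$ for all $z\in J$. By (6), this has probability at most $p^i$ times the probability that $\xi_z>\theta_z$ for all $z\in J$.

In the latter event, $J$ is a union of initial segments of the rows, each sorted in decreasing order. Such a union is determined by the number of new elements contributed by each successive row. So any outcome has at most $\binom{m+i}i$ such sets $J$. Summing over $J$ gives $\mathbb E\binom Xi\le p^i\binom{m+i}i$.

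If $X'$ counts all of $J$, choose a set $\Sigma$ of at most $i$ rows witnessing this. On these rows all entries outside $J$ are at most $\eta$, and $\max_{r\in\Sigma}v_{rz}\in[-\eta,\eta]$ for each $z\in J$. By (6), this has probability at most $p^i$ times the probability that
$$J=\{z:\max_{r\in\Sigma}v_{rz}>\eta\}.$$
For fixed $\Sigma$ these last events are disjoint, and there are at most $\binom{m+i}i$ choices of $\Sigma$. So $X'$ satisfies the same bound. Finally, use $e^{2X}\le\sum_i7^i\binom Xi$. ∎

### 6.2 One link in one move

For a parameter $\eta$ fixed below, divide the interior positions of each newly protected link into $O(1/\eta)$ runs of length at most $\eta$. Initially all these positions are *active*. A *slice* is a maximal sequence of consecutive active positions within one run.

After each move, do the following while some active position has been assigned. Take the source that won it. Deactivate all positions from the first to the last active position won by that source. Call this interval a *detour*. Its two ends have the same owner, and it increases the number of slices by at most one.

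In the end, the maximal detours partition the interior of the link. It thus suffices to show that each link has $O(q^2s)$ detours.

A move *threatens* a slice, and its link, if the slice meets the range. By Lemma 9(c), a link is threatened by at most $s_0=O(s)$ moves. Now consider a slice together with all the earlier slices containing it, and fix a vertex $v$ in it. Each threat to one of these slices gives a walk in $U$ of length at most $101$ from $v$ to a vertex assigned in that move. By Lemma 9(c,d), there are at most $b_0=O(q)$ such threats in total.

Give each slice a *budget*, equal to $b_0$ minus the number of threats so far to it and to the earlier slices containing it. For a link $P$, define
$$\Pi_P=(\text{number of detours})+2\,(\text{sum of the budgets of its slices}).$$
Set
$$\Delta=K^{210},\qquad\beta=4\ln\Delta,\qquad\eta=\frac1{300\,b_0\beta}.$$
Initially $\Pi_P=O(q^2s)$.

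**The radii.** For each slice on which the minimum of $c_z(v)$, over sources and positions, is at most $10$, *boost* one source attaining that minimum. A boosted source has radius $11+\xi_z$, where $\xi_z$ is exponential of rate $\beta$. Every other source has radius $10$. The conditioning in Section 6.3 will ensure that $\xi_z\le1$.

Each $c_z$ varies by at most $\eta$ on a slice. Hence only boosted sources win active positions. The *variables of $P$* are the $\xi_z$ for which $c_z\le12$ somewhere on a slice of $P$.

Suppose that $m\ge1$ slices of $P$ are threatened. Choose a vertex $x_r$ in each, and apply Lemma 11 to the variables of $P$ with $a_{rz}=11-c_z(x_r)$. Put
$$\varphi_P=\exp\big(X+X'-m/(2b_0)\big).$$
For an unthreatened link, put $\varphi_P=1$. Since $p\le1/(100b_0)$, Lemma 11 and Cauchy–Schwarz give $\mathbb E\varphi_P\le1$ for independent variables.

A source winning a position in slice $r$ has $v_{rz}\ge\operatorname{top}_r-2\eta$. So the move creates at most $m+X$ detours. A slice with $\operatorname{top}_r>\eta$ is assigned completely. At most $X'$ sources win positions in the other slices, so at most $X'$ additional slices remain after the move. Every threatened slice loses a unit of budget or disappears. Therefore $\Pi_P$ increases by at most
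$$m+X-2m+2b_0X'\le2b_0\ln\varphi_P.$$
Define the *score* of $P$ as the product of its factors $\varphi_P$ so far. We have shown that
$$\text{number of detours of }P\le O(q^2s)+2b_0\ln(\text{score of }P).\tag{7}$$
We will keep all scores at most $e^{O(qs)}$. By (7), we may then assume inductively that every link has at most $K$ slices.

### 6.3 All links in all moves

**Neighborhoods.** Order the links by the time they were protected. Write $P\sim_rP'$ if, when the younger one was protected, they had active positions at $U$-distance at most $r$. Call them *adjacent* if $P\sim_{200}P'$. Since $U$ and the active sets only shrink, links that share a variable in any move are adjacent.

Regard each vertex $x$ as a dummy link, older than all the others, with one position that is active while $x\in U$.

Each link, real or dummy, has at most $K^{52}$ younger $\sim_{1300}$-neighbors. Indeed, by Lemma 9(c), only $O(s)$ moves can supply them. In one move, the new links within $U$-distance $1300$ of a given slice have distinct types, by the separation rule. By Lemma 9(a), there are at most $s^2(N+1)^2$ such types. Finally, there are at most $K$ slices.

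Let $\mathcal F_x$ be the set of links reachable from $x$ in at most four steps, each to a younger $\sim_{1300}$-neighbor. Then $|\mathcal F_x|\le\Delta$. Whether a link belongs to $\mathcal F_x$ is determined when that link is protected.

If $x$ is an interior vertex of $P$, then **$\mathcal F_x$ contains every link within three adjacency steps of $P$**. To see this, take a sequence of distinct links $x\sim_0P\sim_{200}\cdots$. If an interior member is younger than both its neighbors, delete it. Its interior was entirely in $U$ when it was protected, so its two relations $\sim_a$ and $\sim_b$ can be replaced by $\sim_{a+b+203}$. When no deletion is possible, each member is younger than the previous one, and all parameters are at most $600+609<1300$.

In particular, each link has at most $K\Delta$ variables in a move.

**Blocks.** Put $\Theta=2^{s_0+1}\Delta$. When the score of a link first exceeds $\Theta$, it joins the *block* of an adjacent *head*, if there is one. Otherwise it becomes the head of a new block. We process such links one at a time, so heads are pairwise nonadjacent. We stop and declare *failure* if some $\mathcal F_x$ contains $L^2$ heads.

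In each move, draw the variables conditioned on avoiding the following bad events.

- For a threatened link $P$: one of its variables exceeds $1$, or $\varphi_P>\Delta^2$. This has probability at most $2\Delta^{-2}$.
- For a block: the sum of the scores of its current members grows by a factor of more than $L^3$. This has probability at most $L^{-3}$.

In Fact 3, let $x_A$ be twice the stated probability bound. By the neighborhood property, a bad event shares variables with at most $\Delta$ link events and $L^2$ block events. The same is true of the variables of one link. The corresponding numbers $x_A$ sum to at most $4/\Delta+2/L\le1/2$. So the conditioning is well defined. Moreover, for any set $I$ of pairwise nonadjacent threatened links, the conditioned distribution satisfies
$$\mathbb E\prod_{P\in I}\varphi_P\le2^{|I|}.\tag{8}$$

**Scores stay small.** A block has at most $\Delta$ members, each entering with score at most $\Theta\Delta^2$. Its members lie within $O(1)$ in height of its head, so only $O(s)$ moves threaten any of them. Hence, until failure, every score is at most
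$$\Theta\Delta^3L^{O(s)}=e^{O(qs)}.$$

**Failure is unlikely.** Fix $x$, and number the members of $\mathcal F_x$ in order of appearance. Fix $L^2$ indices in $\{1,\dots,\Delta\}$. For each corresponding link, take its score divided by $2$ for every move that has threatened it. This quantity is $1$ before the link appears, and we freeze it once the score exceeds $\Theta$. Multiply these $L^2$ quantities, and replace the product by $0$ as soon as two of the links are adjacent.

By (8), this product is a nonnegative supermartingale starting at $1$. If all the chosen links become heads, it reaches at least $(\Theta/2^{s_0})^{L^2}=(2\Delta)^{L^2}$. The probability of failure is therefore at most
$$n\,\Delta^{L^2}(2\Delta)^{-L^2}=n\,2^{-L^2}<1.$$
In any run without failure, (7) proves Proposition 10. ∎

## 7. Proof of Theorem 1

Construct the partition of Section 5 with the radii of Proposition 10, and write $o(v)$ for the owner of $v$. For each pair of terminals, fix a shortest path and cut it into *segments* of length between $1$ and $3$. On a segment $Q$, the function $D$ is within a factor $2$ of its minimum $D_Q$. The segment has weight at least $D_Q/q$. So, along a path of weight $\ell$,
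$$\sum_QD_Q\le q\ell.\tag{9}$$
A segment containing a terminal is owned entirely by that terminal, by Lemmas 5 and 9(e). Consider any other segment $Q$.

**From a segment to $O(q)$ links.** Let $v_0$ be one end of $Q$. Let $v_{i+1}$ be the first vertex after $v_i$ that was assigned in an earlier move than $v_i$. This sequence ends at a vertex assigned in the earliest move that assigns any vertex of $Q$. By Lemma 9(c,d), it has $O(q)$ terms.

In the move that assigned $v_i$, take the pointer path from the tail to $v_i$, and continue along $Q$ to $v_{i+1}$. This is a link for that move, and its ends have owners $o(v_i)$ and $o(v_{i+1})$.

Do the same from the other end of $Q$. The last terms of the two sequences were assigned in the same move. The part of $Q$ between them, extended at both ends to the tails, is one more link. Thus the owners of the ends of $Q$ are joined through $O(q)$ links.

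**From links to chains and requests.** For each of these links, choose an interior vertex $x$ and a protected link $P$ of the same type within $U$-distance $3000$, for the same move. Then $D(x)=O(D_Q)$. By Proposition 10, the owners of the ends of $P$ are joined by an $O(D_Q)$-chain with $O(q^2s)$ steps. Record this chain.

Let $a,a'$ be corresponding ends of the link and of $P$. If they are plain, then $o(a)=o(a')$.

Otherwise they are tagged by stars of the same level $j$, with witness sets $Y,Y'$. Both are joined to $x$ by walks of length less than $3500$ through $U$, in stage $j$ or later. By Lemma 9(b,f), $(j,x,Y,Y')$ is a request. Record it. Also record the one-step $O^*(D_Q)$-chains from $o(a)$ to each member of $Y$, and from $o(a')$ to each member of $Y'$. These exist by Lemmas 9(f) and 5.

We have recorded $k^{O(1)}$ chains and requests. Apply Proposition 8 to obtain $F$ and the final minor $M$.

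**The distortion.** Put $\alpha=q^cs$ for a sufficiently large absolute constant $c$. For large $k$ we have $\alpha\le L^{2/3}$. We prove that $d_M\le\alpha d$ by induction over the terminal pairs in order of distance.

Consider a pair at distance $\ell$. The induction hypothesis supplies the assumption of Proposition 8. Every segment of the pair's path has $D_Q=O(\ell)$, so the restrictions on scales in that proposition hold.

Each chain recorded for a segment $Q$ costs $O^*(s)D_Q$ in $M$. For each request, Proposition 7(b) joins a member of $Y$ to a member of $Y'$ using at most $6s$ edges of $F$ and two terminal pairs at distance at most $\varepsilon D(x)<\ell$. The edges cost $O^*(s)D_Q$ in total. By induction, the two pairs cost $O(\alpha\varepsilon)D_Q$.

So the owners of the ends of each link are at $d_M$-distance at most $(O^*(s)+O(\alpha\varepsilon))D_Q$. Summing over the $O(q)$ links of each segment and using (9), the given pair has $d_M$-distance at most
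$$\big(O^*(s)+O(q^2\varepsilon\alpha)\big)\ell=\big(O^*(s)+O(\alpha/q)\big)\ell.$$
The hidden constants and exponents do not depend on $c$. For $c$ and $k$ large enough, this is at most $\alpha\ell$, which completes the induction. Since $s=O(\sqrt{\log k})$ and $q=O(\log\log k)$, Theorem 1 follows. ∎

It remains open whether the factor $(\log\log k)^c$ can be removed.

## References

[B] J. Beck. An algorithmic approach to the Lovász local lemma I. *Random Structures & Algorithms*, 1991.

[BP] U. Ben-Levy, M. Parter. New $(\alpha,\beta)$ spanners and hopsets. SODA 2020.

[CCCZ] K. Chandrasekaran, C. Chekuri, Q. Chen, W. Zhu. Improved lower bound for Steiner point removal. arXiv:2610.00177, 2026.

[CCLMST] H.-C. Chang, J. Conroy, H. Le, L. Milenković, S. Solomon, C. Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. SODA 2024.

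[Ch] Y. K. Cheung. Steiner point removal: distant terminals don't (really) bother. SODA 2018.

[Co] E. Cohen. Size-estimation framework with applications to transitive closure and reachability. *J. Comput. Syst. Sci.*, 1997.

[CT] Y. Chen, Z. Tan. An $\tilde\Omega(\sqrt{\log|T|})$ lower bound for Steiner point removal. SODA 2024.

[CXKR] T.-H. H. Chan, D. Xia, G. Konjevod, A. Richa. A tight lower bound for the Steiner point removal problem on trees. APPROX 2006.

[EGKRTT] M. Englert, A. Gupta, R. Krauthgamer, H. Räcke, I. Talgam-Cohen, K. Talwar. Vertex sparsifiers: new results from old techniques. *SIAM J. Comput.*, 2014.

[F] A. Filtser. Steiner point removal with distortion $O(\log k)$, using the Noisy-Voronoi algorithm. arXiv:1808.02800, 2018. Preliminary version in SODA 2018.

[G] A. Gupta. Steiner points in tree metrics don't (really) help. SODA 2001.

[HSS] B. Haeupler, B. Saha, A. Srinivasan. New constructive aspects of the Lovász local lemma. *J. ACM*, 2011. arXiv:1001.1231.

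[KKN] L. Kamma, R. Krauthgamer, H. L. Nguyen. Cutting corners cheaply, or how to remove Steiner points. *SIAM J. Comput.*, 2015.

[KNZ] R. Krauthgamer, H. L. Nguyen, T. Zondiner. Preserving terminal distances using minors. *SIAM J. Discrete Math.*, 2014.

[MPVX] G. L. Miller, R. Peng, A. Vladu, S. C. Xu. Improved parallel algorithms for spanners and hopsets. SPAA 2015.

[MPX] G. L. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.

[TZ] M. Thorup, U. Zwick. Approximate distance oracles. *J. ACM*, 2005.
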